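\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Cc}{{\mathbb C}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\cc}{{\bf c}}
\newcommand{\Ff}{\mathcal{G}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}

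\title[Stability of shifts on cut-and-project sets]{Stability of shifts, universal interpolation, and cut-and-project sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma\subset\R^n$ be a cut-and-project set with a Euclidean internal space of any dimension and any Jordan measurable window. We prove that $\Gamma$ is a universal set of interpolation and of sampling, unless it lies on a locally finite family of parallel affine subspaces of dimension between $1$ and $n-1$, in which case it is neither. On the line there are no exceptions. Universality was known for a one-dimensional internal space with an interval as the window. Outside the exceptional case it follows that the $\Gamma$-shifts of a generator $\Ff$ from the Wiener amalgam space are stable exactly when the measure of $\{\hat\Ff\neq0\}$ exceeds the density of $\Gamma$.
\end{abstract}
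\maketitle

\section{Introduction}

\subsection{Sampling and interpolation in Paley--Wiener spaces}
We normalize the Fourier transform by
$$\hat f(\xi)=\int_{\R^n}e^{-2\pi i x\cdot\xi}f(x)\,dx,$$
and call the support of $\hat f$ the spectrum of $f$. The space $PW_S$ is formed by the functions $f\in L^2(\R^n)$ with $\hat f=0$ a.e. outside $S$. We write $|S|$ for the measure of $S$ and $B_r$ for the closed ball of radius $r$ about the origin.

Let $\Gamma\subset\R^n$ be separated, that is, the distances between its points are bounded away from zero. It is an {\it interpolation set} for $PW_S$ if the map $f\mapsto f|_\Gamma$ attains every element of $l^2(\Gamma)$. It is a {\it sampling set} if $\|f\|_2\le C\|f|_\Gamma\|_2$ on $PW_S$. We say that $\Gamma$ has uniform density $D(\Gamma)$ if $\#(\Gamma\cap(x+B_r))/|B_r|\to D(\Gamma)$ as $r\to\infty$, uniformly in $x$.

\begin{theorem}[Landau \cite{landau}]\label{landau}
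Let $S$ be bounded, and let $\Gamma$ be a separated set with a uniform density. If $\Gamma$ is an interpolation set for $PW_S$, then $D(\Gamma)\le|S|$. If it is a sampling set, then $D(\Gamma)\ge|S|$.
\end{theorem}

The first assertion also holds with the upper uniform density in place of $D(\Gamma)$. When $S$ is an interval on the line, the strict inequalities are sufficient, by the theorems of Beurling and Kahane. For disconnected spectra, and in several dimensions, they are not, see \cite{ou}. The following notion is due to Olevskii and Ulanovskii \cite{ou08}, who gave the first examples.

\begin{definition}
A separated set $\Gamma$ with a uniform density is a universal interpolation set if it is an interpolation set for $PW_S$ whenever $S$ is open and $|S|>D(\Gamma)$. It is a universal sampling set if it is a sampling set for $PW_S$ whenever $S$ is compact and $|S|<D(\Gamma)$.
\end{definition}

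\subsection{Cut-and-project sets}
Let $n,m\ge1$, and let $L\subset\R^n\times\R^m$ be a lattice with covolume $|L|$ and dual lattice $L^*$. Denote by $p_1,p_2$ the projections onto the two factors. For a bounded set $\Omega\subset\R^m$, the set
$$\Gamma(\Omega):=\{p_1l:\ l\in L,\ p_2l\in\Omega\}\subset\R^n$$
is separated. We call it a {\it cut-and-project set} if $p_1$ is injective on $L$, the group $p_2L$ is dense, and the window $\Omega$ satisfies $|\Omega|>0$, $|\partial\Omega|=0$. It then has uniform density
$$D(\Gamma(\Omega))=|\Omega|/|L|.$$
These sets were introduced by Meyer \cite{meyer}. They are the standard model of a quasicrystal, see \cite{bg}.

\subsection{Main problem}
Let $Q=(0,1)^n$, and let $W$ be the Wiener amalgam space, with the norm $\sum_{k\in\Z^n}\|\Ff\|_{L^\infty(k+Q)}$. The $\Gamma$-shifts of $\Ff\in W$ are {\it $l^p$-stable} if, for some $C_1,C_2>0$,
\begin{equation}\label{stab}
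C_1\|\cc\|_p\le\Big\|\sum_{\gamma\in\Gamma}c_\gamma\Ff(\cdot-\gamma)\Big\|_p\le C_2\|\cc\|_p,\qquad \cc\in l^p(\Gamma).
\end{equation}
They are {\it stable} if this holds for all $1\le p\le\infty$.

Ulanovskii and Zlotnikov \cite{uz} asked which pairs $\Gamma,\Ff$ satisfy \eqref{stab}, and obtained two criteria on the line. When $|\hat\Ff|^2\in W$, $l^2$-stability means that $\Gamma$ is an interpolation set for some space $PW_{\{|\hat\Ff|>r\}}$. When $\Ff$ is continuous and the zero set of $\hat\Ff$ is locally finite, the obstructions to stability are crystalline measures. They also observed that for universal interpolation sets the first criterion depends only on the measure of $\{\hat\Ff\ne0\}$. For quasicrystals, this leads to

\begin{problem}
Which cut-and-project sets are universal?
\end{problem}

The closest earlier result concerns the so-called simple quasicrystals.

\begin{theorem}[Matei and Meyer \cite{mm}]\label{mm}
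Let $m=1$, and let both $p_1$ and $p_2$ be injective on $L$ with dense images. If $\Omega$ is an interval, then $\Gamma(\Omega)$ is a universal interpolation set and a universal sampling set.
\end{theorem}

Its proof exchanges the window with the spectrum by duality and then applies the theorems of Beurling and Kahane. For this reason it needs the window to be an interval. Simple quasicrystals were later studied at the critical density \cite{gl} and in locally compact abelian groups \cite{aacm}. For general windows, Richard and Schumacher \cite{rs} proved sampling and interpolation sufficiently far from the critical density. Universal uniqueness sets, for which no stability is required, were recently constructed in \cite{bflt}. To our knowledge, the problem was open even for $n=m=1$ and a general window consisting of two intervals.

We solve it for all $n$, $m$ and $\Omega$. The two main results are the following.

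\begin{itemize}
\item Theorem \ref{main} (Section 2): a cut-and-project set is universal, in either sense, if and only if it does not lie on a locally finite family of parallel affine subspaces of dimension between $1$ and $n-1$. In particular, every cut-and-project set on the line is universal.
\item Theorem \ref{shifts} (Section 3): for these sets and every $\Ff\in W$, the $\Gamma$-shifts of $\Ff$ are stable if and only if $|\{\hat\Ff\ne0\}|>D(\Gamma)$.
\end{itemize}

In Section 4 both are deduced from one statement about lattices, Theorem \ref{key}, which is proved in Section 5.

\section{Cut-and-project sets and universal interpolation}

\subsection{Irreducible lattices}
A subspace of $\R^n\times\R^m$ is {\it rational} if it is spanned by vectors of $L$. It is {\it split} if it has the form $U_1\times U_2$ with $U_1\subset\R^n$ and $U_2\subset\R^m$.

\begin{definition}
The lattice $L$ is irreducible if its only split rational subspaces are $\{0\}$ and $\R^n\times\R^m$.
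\end{definition}

\begin{theorem}\label{main}
For a cut-and-project set $\Gamma=\Gamma(\Omega)\subset\R^n$, these four conditions are equivalent:

{\rm(i)} $\Gamma$ is a universal interpolation set;

{\rm(ii)} $\Gamma$ is a universal sampling set;

{\rm(iii)} $L$ is irreducible;

{\rm(iv)} there is no linear subspace $\{0\}\ne U\ne\R^n$ such that the image of $\Gamma$ in $\R^n/U$ is locally finite.
\end{theorem}

Thus the window plays no role. For $m=1$, irreducibility is exactly the assumption on $L$ in Theorem \ref{mm}.

\begin{example}
For $n=1$ condition {\rm(iv)} always holds. So the set $\{a+b\sqrt2:a,b\in\Z,\ a-b\sqrt2\in\Omega\}$ is universal for every window $\Omega$. So is the set of real numbers in $\Z[\sqrt[3]2]$ whose non-real conjugates lie in the unit disc.
\end{example}

\begin{example}
Almost every lattice is irreducible, in any dimensions. For an explicit example, let $F$ be a number field of prime degree and $L$ its ring of integers. Divide the factors of $F\otimes\R=\R^{r_1}\times\Cc^{r_2}$ into two non-empty groups, and take these as $\R^n$ and $\R^m$. Then $L$ is irreducible.
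\end{example}

Indeed, the elements of $F$ which preserve a split rational subspace $U$ form a subfield $F'$. The algebra $F'\otimes\R$ contains the idempotent $(1,0)$, so $F'\neq\Q$. Hence $F'=F$ and $U$ is trivial.

\begin{example}
The product of two cut-and-project sets violates {\rm(iv)}, and so does the vertex set of the Ammann--Beenker tiling. These sets are not universal.
\end{example}

\subsection{Interpolating functions}
The essential part of Theorem \ref{main} is contained in

\begin{theorem}\label{key}
Let $L$ be irreducible. Let $\Omega\subset\R^m$ be compact and $S\subset\R^n$ be open, with $|S|>|\Omega|/|L|$. Then there is a Schwartz function $F$, whose spectrum is a compact subset of $S$, such that
$$F(0)=1,\qquad F(\gamma)=0,\quad\gamma\in\Gamma(\Omega)\setminus\{0\}.$$
\end{theorem}

One may view this as a continuous counterpart of Chebotarev's theorem that the Fourier matrix of prime order has no vanishing minors, see \cite{tao}.

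We outline the proof. A dimension count gives a non-zero function which vanishes on $\Gamma(\Omega+y)$ for some $y$. A translate of it solves our problem for a shifted window, one which does not contain the origin. We then move the window continuously back to its original position. The obstructions to carrying the solution along lie in the homology of a Koszul complex. After an arbitrarily small enlargement of the spectrum and shrinking of the window, this homology has finite rank. By irreducibility, it changes only over a discrete subset of $\Cc^n$ as the window moves. A residue at the origin then produces $F$.

Several ingredients have known origins. The dimension count uses von Neumann dimension, as in \cite{atiyah}. Koszul complexes were applied to division problems by H\"ormander \cite{hor} and to commuting operators by Taylor \cite{taylor}. Lemma \ref{zero} follows the scheme of the zero estimates of Masser--W\"ustholz and Philippon \cite{mw,phil}. Local systems made of images of homology maps appear in persistence theory \cite{mp}. Wronskians of translates were recently used for a one-dimensional sampling problem in \cite{fp}. The passage from interpolation to sampling is the duality of \cite{mm}.

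\begin{remark}
The proof gives no estimates of the sampling and interpolation constants. Theorem \ref{main} says nothing about the critical case $|S|=D(\Gamma)$, for which see \cite{gl}.
\end{remark}

\section{Stability of shifts and spectral gaps}

In this section $\Gamma$ is a cut-and-project set whose lattice is irreducible. On the line, it may be any cut-and-project set.

\subsection{A criterion for all generators}

\begin{theorem}\label{shifts}
For $\Ff\in W$, these three conditions are equivalent:

{\rm(i)} the $\Gamma$-shifts of $\Ff$ are stable;

{\rm(ii)} the $\Gamma$-shifts of $\Ff$ are $l^2$-stable;

{\rm(iii)} $|\{\xi\in\R^n:\hat\Ff(\xi)\ne0\}|>D(\Gamma)$.
\end{theorem}

No assumption is made on the structure of the zero set of $\hat\Ff$, and the critical case is included.

\subsection{Measures supported by $\Gamma$}
In \cite[Theorem 3.3]{uz}, instability is caused by measures with a locally finite spectrum. For measures on our sets $\Gamma$, one can determine exactly how large the complement of the spectrum can be.

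\begin{corollary}\label{gaps}
Let $\mu=\sum_{\gamma\in\Gamma}c_\gamma\delta_\gamma$ be a non-zero tempered measure. Then the complement of its spectrum has measure at most $D(\Gamma)$. Conversely, every compact set of measure less than $D(\Gamma)$ is disjoint from the spectrum of some such $\mu$ with bounded coefficients.
\end{corollary}

\section{Universal interpolation and stability of shifts: Proofs}

\subsection{Properties of irreducible lattices}

\begin{lemma}\label{irr}
Let $L$ be irreducible.

{\rm(a)} The lattice $L^*$ is irreducible, and $p_1,p_2$ are injective on $L$ with dense images.

{\rm(b)} Let $H\ne\R^n$ be a closed subgroup of $\R^n$, and let $\eta>0$. If the image of $\Gamma(B_\eta)$ in $\R^n/H$ is locally finite, then $H=\{0\}$.
\end{lemma}

\begin{proof}
(a) The orthogonal complement of a split $L^*$-rational subspace is split and $L$-rational. So $L^*$ is irreducible. A non-zero lattice vector in one of the two factors would span a split line. Hence $p_1,p_2$ are injective on $L$ and on $L^*$. The latter is equivalent to the density of $p_2L$ and $p_1L$.

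(b) Let $G$ be the closure of $L+(H\times\{0\})$, and let $G_0,H_0$ be the identity components of $G,H$. The subspace $G_0$ is rational, because $G/L$ is a closed subgroup of a torus. By assumption, a point of $\Gamma(B_\eta)$ which is sufficiently close to $H$ belongs to $H$. Therefore all sufficiently small elements of $G$ lie in $H_0\times\R^m$, and
$$H_0\times\{0\}\subset G_0\subset H_0\times\R^m.$$
So $G_0$ is split and proper, whence $G_0=\{0\}$. Then $L$ has finite index in $G$, and for each $h\in H$ a multiple of $(h,0)$ lies in $L$. By (a), $h=0$.
\end{proof}

For the rest of this section we assume Theorem \ref{key}.

\subsection{Proof of Theorem \ref{main}}

{\bf Step 1.} (iii) $\to$ (i). Let $S$ be open and $|S|>D(\Gamma)$. Take $\epsilon>0$ with $|\overline\Omega+B_\epsilon|<|S||L|$, and a finite $\epsilon$-net $\{y_k\}$ in $\Omega$. Let $F_k$ be the function given by Theorem \ref{key} for the compact set $\overline\Omega-y_k+B_\epsilon$. For $\gamma=p_1l\in\Gamma$, choose $k(\gamma)$ with $|p_2l-y_{k(\gamma)}|\le\epsilon$. Then
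\begin{equation}\label{dual}
F_{k(\gamma)}(\gamma'-\gamma)=\delta_{\gamma,\gamma'},\qquad\gamma,\gamma'\in\Gamma.
\end{equation}
Only finitely many Schwartz functions occur here. So for $\cc\in l^2(\Gamma)$ the sum $\sum_\gamma c_\gamma F_{k(\gamma)}(\cdot-\gamma)$ belongs to $PW_S$, and it interpolates $\cc$.

{\bf Step 2.} (iii) $\to$ (ii). Let $K\subset\R^n$ be compact with $|K|<D(\Gamma)$, that is, $|\Omega|>|K|/|L^*|$. Apply Theorem \ref{key} to $L^*$ with the two factors interchanged. It gives a smooth function $\psi$ supported in the interior of $\Omega$ such that
$$\hat\psi(0)=1,\qquad\hat\psi(p_2k)=0\quad\text{for }k\in L^*\setminus\{0\},\ p_1k\in K.$$
For every Schwartz function $f$, Poisson's formula reads
\begin{equation}\label{poisson}
|L|\sum_{l\in L}f(p_1l)\psi(p_2l)e^{-2\pi i\xi\cdot p_1l}=\sum_{k\in L^*}\hat f(\xi+p_1k)\hat\psi(p_2k).
\end{equation}

Now let $S$ be compact with $|S|<D(\Gamma)$. Take $\epsilon$ small, $\xi_0\in\R^n$ and $K=S-\xi_0+B_{2\epsilon}$. If the spectrum of $f$ lies in $S+B_\epsilon$, the right side of \eqref{poisson} equals $\hat f(\xi)$ on $\xi_0+B_\epsilon$. By Bessel's inequality for separated frequencies,
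$$\int_{\xi_0+B_\epsilon}|\hat f|^2\le C\sum_{\gamma\in\Gamma}|f(\gamma)|^2.$$
Finitely many such balls cover $S+B_\epsilon$. This proves the sampling inequality for these $f$, and by approximation for all $f\in PW_S$.

{\bf Step 3.} (iii) $\to$ (iv). The set $\Gamma$ contains a translate of some $\Gamma(B_\eta)$, so Lemma \ref{irr}(b) applies.

{\bf Step 4.} Let $U_1\times U_2$ be a non-trivial split rational subspace. We show that (i), (ii) and (iv) all fail. Since $p_1$ is injective on $L$, we have $U_1\ne\{0\}$. Since $p_2L$ is dense, $U_1\ne\R^n$. The image of $L$ in $U_1^\perp\times U_2^\perp$ is a lattice. Hence the projection $\Gamma'$ of $\Gamma$ to $U_1^\perp$ is separated, and (iv) fails.

Consider $S=S_1\times S_2$, with balls $S_1\subset U_1$ and $S_2\subset U_1^\perp$. Every separated set is an interpolation set for a sufficiently large ball. So for large $S_2$ there is a non-zero $f_2\in PW_{S_2}$ vanishing on $\Gamma'$. Then $f_1\otimes f_2$ vanishes on $\Gamma$ for every $f_1\in PW_{S_1}$. Taking $S_1$ small, we see that (ii) fails.

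For small $\eta$, the set $\Gamma$ contains a translate of
$$\Gamma_1=\{p_1l:\ l\in L\cap(U_1\times U_2),\ |p_2l|\le\eta\},$$
which is relatively dense in $U_1$. If $\Gamma$ is an interpolation set for $PW_S$, restriction to a translate of $U_1$ shows that $\Gamma_1$ is an interpolation set for $PW_{S_1}$. By Landau's theorem this is false for small $S_1$, however large $S_2$ is. So (i) fails. \qed

\subsection{Proof of Theorem \ref{shifts}}
We use the standard fact that for $h\in W$ the operators $\cc\mapsto\sum c_\gamma h(\cdot-\gamma)$ and $f\mapsto\{\int f(x)h(x-\gamma)\,dx\}$ are bounded between $l^p(\Gamma)$ and $L^p$, for all $p$. Clearly (i) implies (ii).

(iii) $\to$ (i). Take the functions $F_k$ from \eqref{dual} for the open set $S=\{\xi:\hat\Ff(-\xi)\ne0\}$. By the local Wiener--L\'evy theorem, there is $v_k\in L^1$ with $\hat v_k(\xi)\hat\Ff(-\xi)=1$ on the spectrum of $F_k$. Then $h_k=v_k*F_k$ belongs to $W$, and $\int\Ff(x-t)h_k(x)\,dx=F_k(t)$. For $f=\sum c_\gamma\Ff(\cdot-\gamma)$, it follows from \eqref{dual} that
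$$c_\gamma=\int f(x)h_{k(\gamma)}(x-\gamma)\,dx.$$
Hence $\|\cc\|_p\le C\|f\|_p$.

(ii) $\to$ (iii). We argue as in \cite[Theorem 2.5]{uz}. The norm of the operator $\cc\mapsto\sum c_\gamma h(\cdot-\gamma)$ from $l^2$ to $L^2$ is at most $C\sum_k\|h\|_{L^2(k+Q)}$. In this last norm, $\Ff$ is a limit of convolutions $\Ff*\varphi$, where $\varphi$ is a Schwartz function with compact spectrum. So the shifts of some $\Ff*\varphi$ are $l^2$-stable, and for some $R$ and $c>0$,
$$\int_{B_R}\Big|\sum_\gamma c_\gamma e^{-2\pi i\gamma\cdot\xi}\Big|^2|\hat\Ff(\xi)|^2\,d\xi\ge c\|\cc\|_2^2.$$
By Bessel's inequality, the set where $|\hat\Ff|<r$ contributes at most $Cr^2\|\cc\|_2^2$. Therefore, for small $r$, $\Gamma$ is an interpolation set for $PW_K$ with $K=B_R\cap\{|\hat\Ff|\ge r\}$. Theorem \ref{landau} gives $|K|\ge D(\Gamma)$. The set $K$ is a compact subset of the open set $\{\hat\Ff\ne0\}$, so the latter has strictly larger measure. \qed

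\subsection{Proof of Corollary \ref{gaps}}
Suppose that $\hat\mu$ vanishes on an open set $-S$ with $|S|>D(\Gamma)$. Applying $\mu$ to the functions in \eqref{dual}, we get $c_\gamma=0$ for all $\gamma$.

Conversely, let $K$ be compact, $|K|<D(\Gamma)$ and $0\notin K$. By \eqref{poisson}, the measure $\mu=|L|\sum_l\psi(p_2l)\delta_{p_1l}$ satisfies $\hat\mu=\sum_k\hat\psi(p_2k)\delta_{-p_1k}$. It is non-zero, and $\hat\mu$ vanishes on $-K$. Take for $-K$ a neighborhood of a distant translate of the given compact set, and multiply $\mu$ by an exponential. \qed

\section{Interpolating functions: Proofs}

This section proves Theorem \ref{key}. Throughout, $L$ is irreducible.

\subsection{Mean dimension}
Equip the torus $(\R^n\times\R^m)/L$ with its Haar probability measure. For $\omega=(x,y)+L$ and a compact set $K\subset\R^m$, put
$$\Gamma_\omega(K):=\Gamma(y+K)-x.$$
This is a stationary random subset of $\R^n$ of intensity $|K|/|L|$, and it is separated uniformly in $\omega$. Note that $\Gamma_\omega(K)-\Gamma_\omega(K)\subset\Gamma(K-K)$.

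Let $\R^n$ act on a probability space, preserving the measure. A measurable family of bounded operators between spaces of the form $L^2(\R^n;\Cc^r)$ is {\it covariant} if this action corresponds to conjugation by translations. If the orthogonal projections $\Pi_\omega$ onto subspaces $H_\omega$ form a covariant family, set
$$\dim H:=\Ex\operatorname{tr}({\bf 1}_Q\Pi_\omega{\bf 1}_Q).$$
Thus $\dim PW_S=|S|$. Identifying $l^2(\Gamma_\omega(K))$ with the span of disjointly supported shifts of a bump function, we see that it has dimension $|K|/|L|$.

\begin{lemma}\label{dim}
Let $A_\omega:(PW_S)^r\to H_\omega$ be a covariant family, and let $\dim H<r|S|$. Then $\ker A_\omega\ne\{0\}$ with positive probability. If $H_\omega$ does not depend on $\omega$, this holds almost surely.
\end{lemma}

\begin{proof}
Suppose that $A_\omega$ is almost surely injective, and let $U_\omega$ be the partial isometry in its polar decomposition. Using Hilbert--Schmidt norms and covariance, we get
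$$r|S|=\sum_{k\in\Z^n}\Ex\|{\bf 1}_{Q+k}U_\omega{\bf 1}_Q\|_{HS}^2=\sum_{k\in\Z^n}\Ex\|{\bf 1}_{Q}U_\omega{\bf 1}_{Q-k}\|_{HS}^2\le\dim H,$$
a contradiction. For the second assertion, condition on the invariant event that $A_\omega$ is injective.
\end{proof}

\subsection{Moving the window}
We may assume that $0\in\Omega$. Choose closed cubes $P_1,\dots,P_N$ with sides parallel to the axes, and $s_0>0$, such that the cubes $P_i+[-s_0,s_0]^n$ are disjoint subsets of $S$ and
\begin{equation}\label{room}
\sum_i|P_i|>|\Omega+B_{s_0}|/|L|.
\end{equation}
Let $S(s)=\bigcup_i(P_i+[-s,s]^n)$, and let $E(s)$ be the space of Schwartz functions with spectrum in $S(s)$. Each $f\in E(s)$ splits as $f_1+\dots+f_N$ according to the cubes. We write $\vec f=(f_1,\dots,f_N)$.

Order the set $\Pp=(0,s_0)\times\R^m$ by
$$(s,y)\le(s',y')\quad\Longleftrightarrow\quad|y-y'|\le s'-s.$$
We call $s$ the {\it level} of $a=(s,y)$, and write $a\pm\eta=(s\pm\eta,y)$. Define
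$$V(s,y):=\{f\in E(s):\ f=0\text{ on }\Gamma(y+\Omega+B_{s_0-s})\}.$$
Then $V(a)\subset V(b)$ for $a\le b$. For $l\in L$, translation by $p_1l$ maps $V(s,y)$ onto $V(s,y+p_2l)$.

\begin{lemma}\label{start}
There are $a_1=(s_1,y_1)\in\Pp$ and $f_*\in V(a_1)$ with $f_*(0)=1$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{dim} and \eqref{room} to the operator of restriction from $PW_{S(0)}$ to $\Gamma_\omega(\Omega+B_{s_0})$. For some $y$, we obtain a non-zero function in $PW_{S(0)}$ vanishing on $\Gamma(y+\Omega+B_{s_0})$. Its product with a Schwartz function of small spectrum is a non-zero element of $V(s_0/2,y)$. This element is non-zero at some point of the dense set $p_1L$. Translate that point to the origin and normalize.
\end{proof}

On the line the proof can now be completed at once. The general argument covers this case as well, but the short version shows the idea.

\begin{proof}[Proof of Theorem \ref{key} for $n=1$]
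Let $M(a)$ be the span of $\{\vec f:f\in V(a)\}$ over the field of meromorphic functions. Its dimension is at most $N$, is non-decreasing in $a$, and is invariant under $y\mapsto y+p_2l$. Since $p_2L$ is dense, there are $t>s_1$ and $\eta>0$ such that $\dim M(s,y)$ takes one value for all $y$ and all $|s-t|\le\eta$. If $|y-y'|\le\eta$, then
$$M(t,y)=M(t+\eta,y)=M(t,y').$$
So $M(t,y)$ does not depend on $y$. Hence $\vec f_*=\sum_k m_k\vec g_k$, with meromorphic $m_k$ and $g_k\in V(t,0)$.

Replace each $m_k$ by the sum of the terms of non-positive degree in its Laurent series at $0$. The resulting vector function is entire, and equals $\vec f_*(0)$ at the origin. By the Paley--Wiener theorem, its $i$-th component is a Schwartz function with spectrum in the interval $P_i+[-t,t]$. The sum of the components is the required $F$.
\end{proof}

\subsection{A zero estimate}
Let $\Rr$ be the ring of Fourier transforms of compactly supported distributions on $\R^n$, regarded as entire functions of $z\in\Cc^n$. It is an integral domain which contains the polynomials.

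\begin{lemma}\label{zero}
For every non-zero $g\in\Rr$ and every $\eta>0$, the analytic set
$$\Sigma_\eta:=\{z\in\Cc^n:\ g(z+\gamma)=0\text{ for all }\gamma\in\Gamma(B_\eta)\}$$
is discrete.
\end{lemma}

The proof uses three facts from pluripotential theory, see \cite{dem}.

(a) The Chern--Levine--Nirenberg inequality: smooth plurisubharmonic functions on $\Cc^n$ satisfy
$$\int_{|z|<R}dd^cu_1\wedge\dots\wedge dd^cu_n\le C_n\prod_j\sup_{|z|<2R}|u_j|.$$
By scaling, $C_n$ does not depend on $R$.

(b) Let $u$ be plurisubharmonic, and locally bounded outside an analytic set $\Sigma$ of dimension at most $k<n$. Let $u(z)\le\log|z-\zeta|+O(1)$ near each $\zeta\in\Sigma$. If smooth plurisubharmonic functions $u_\epsilon$ decrease to $u$, then $(dd^cu_\epsilon)^{n-k}$ converges weakly. The limit dominates a constant $c_n>0$ times the current of integration over the $k$-dimensional part of $\Sigma$.

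(c) Lelong's inequality: an analytic set of pure dimension $k$ has volume at least $c_kT^{2k}$ in a ball of radius $T$ centered on the set.

\begin{proof}
{\bf Step 1.} Multiplying $g$ by another function only enlarges $\Sigma_\eta$. So we may assume that $g$ is a Schwartz function. Suppose that $\Sigma_\eta$ is not discrete. As $\eta$ decreases, $\Sigma_\eta$ increases and stays within $\{g=0\}$. Decreasing $\eta$, we may assume that $\dim\Sigma_\delta=k$ for all $0<\delta\le2\eta$, where $1\le k\le n-1$.

Let $Y$ be a $k$-dimensional irreducible component of $\Sigma_{2\eta}$. The sets $Y+\gamma$, $\gamma\in\Gamma(B_\eta)$, are irreducible components of $\Sigma_\eta$. So only finitely many different ones meet a given compact set. Put $H=\{x\in\R^n:Y+x=Y\}$. This closed subgroup is not $\R^n$, since $Y\ne\Cc^n$. By what we have just seen, the image of $\Gamma(B_\eta)$ in $\R^n/H$ is locally finite. Lemma \ref{irr}(b) gives $H=\{0\}$. Thus all real translates of $Y$ are different.

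{\bf Step 2.} Set
$$\Phi_\omega(z)=\sum_{\gamma\in\Gamma_\omega(B_\eta)}|g(z-\gamma)|^2,\qquad u_{\omega,\epsilon}=\log(\Phi_\omega+\epsilon).$$
Then $\Phi_\omega(z)\le Ce^{C|\im z|}$ uniformly in $\omega$, and $u_{\omega,\epsilon}$ is smooth and plurisubharmonic. The set $\Gamma_\omega(B_\eta)$ contains a translate of $\Gamma(B_{\eta/2})$, so the zero set of $\Phi_\omega$ has dimension at most $k$. This zero set contains $Y+\gamma$ for all $\gamma\in\Gamma_\omega(B_\eta)$.

Fix $T$. Put $\beta=dd^c|z|^2$, $\chi=(T^2+|\im z|^2)^{1/2}$ and $Q_T=Q+i\{|y|<T\}$. By (a),
$$\int_{|z|<R}(dd^cu_{\omega,\epsilon})^{n-k}\wedge(dd^c\chi)^k\le C(1+R+|\log\epsilon|)^{n-k}(R+T)^k.$$
For $|\im z|<T$ we have $dd^c\chi\ge c\beta/T$. For large $R$, the ball $|z|<R$ contains at least $cR^n$ disjoint real translates of $Q_T$. Take expectations, use stationarity, divide by $R^n$ and let $R\to\infty$. This gives
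$$\Ex\int_{Q_T}(dd^cu_{\omega,\epsilon})^{n-k}\wedge\beta^k\le CT^k,$$
with $C$ independent of $\epsilon$ and $T$.

{\bf Step 3.} Let $\epsilon\to0$. By (b), Step 1 and Fatou's lemma,
$$CT^k\ge\Ex\sum_{\gamma\in\Gamma_\omega(B_\eta)}\vol\big((Y+\gamma)\cap Q_T\big)=\frac{|B_\eta|}{|L|}\vol\big(Y\cap\{|\im z|<T\}\big).$$
By (c), the right side is at least $cT^{2k}$ for large $T$. This is impossible, as $k\ge1$.
\end{proof}

\subsection{The Koszul complex}
For $a\in\Pp$ and $0\le j\le n$, let $\Kk_j(a)$ be the space of Schwartz functions
$$c:\R^n\times\R^n\to\textstyle\bigwedge^j\Cc^n,\qquad c=\sum_{|I|=j}c_I(w,z)e_I,$$
which have compact spectrum and satisfy $c_I(\cdot,z)\in V(a)$ for all $I$ and $z$. The ring $\Rr$ acts on this space by multiplication by $g(z)$. Put $u=w-z$, and let $\partial$ be the interior product with $u$:
$$\partial e_I=\sum_{i\in I}\pm u_ie_{I\setminus\{i\}}.$$
Then $\partial$ is $\Rr$-linear, $\partial^2=0$, and
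\begin{equation}\label{homotopy}
u_ic=\partial(e_i\wedge c)\quad\text{whenever }\partial c=0.
\end{equation}

Fix $j$. Denote by $\Zz(a)$, $\Bb(a)$ and $H_j(a)=\Zz(a)/\Bb(a)$ the cycles, the boundaries and the homology in degree $j$. For $a\le b$, let $J(a,b)$ be the image of $H_j(a)$ in $H_j(b)$. The {\it rank} of an $\Rr$-module is its dimension after tensoring with the field of fractions. For $l\in L$, the translation
$$T_lc(w,z)=c(w-p_1l,z-p_1l)$$
commutes with $\partial$, maps $\Kk_j(s,y)$ onto $\Kk_j(s,y+p_2l)$, and preserves ranks.

\begin{lemma}\label{rank}
If $s<s'$, then $J((s,0),(s',0))$ has finite rank.
\end{lemma}

\begin{proof}
Put $\delta=(s'-s)/4$. Fix a Schwartz function $\varphi$ with spectrum in $[-\delta,\delta]^n$ and $\varphi(0)=1$.

{\bf Step 1.} We first give a sufficient condition for a cycle to be a boundary. Let
$$\sigma_i(u)=\frac{e^{2\pi i\delta u_i}-1}{2\pi i\delta}=u_i\kappa_i(u),\qquad\kappa_I=\prod_{i\in I}\kappa_i,\qquad\kappa=\prod_{i=1}^n\kappa_i.$$
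The functions $\kappa_I$ are bounded, have spectrum in $[0,\delta]^n$, and equal $1$ at the origin. Let $\partial_\sigma$ be the interior product with $\sigma(u)$. Define
$$\mathsf Ae_I=\kappa_{I^c}(u)e_I,\qquad\mathsf De_I=\kappa_I(u)e_I.$$
Then $\partial_\sigma\mathsf A=\mathsf A\partial$, $\partial\mathsf D=\mathsf D\partial_\sigma$ and $\mathsf{DA}=\kappa$.

Let $c$ have compact spectrum and satisfy $\partial c=0$, $c_I(\cdot,z)\in V(s+2\delta,0)$, and $|c|\le C_M(1+|u|)^{-M}$ for all $M$. Suppose that each $c_I(\cdot,z)$ has spectrum in $S(s)$. We claim that
\begin{equation}\label{period}
\sum_{\lambda\in\delta^{-1}\Z^n}(\kappa\mathsf Ac)(w,z+\lambda)\equiv0\quad\Longrightarrow\quad\varphi(z)c\in\Bb(s',0).
\end{equation}

Since $\sigma$ is $\delta^{-1}\Z^n$-periodic, each function $c^\lambda=\mathsf D[(\mathsf Ac)(w,z+\lambda)]$ is a $\partial$-cycle. The assumption in \eqref{period} gives
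$$\kappa(u)^2c=-\sum_{\lambda\ne0}\kappa(u-\lambda)c^\lambda.$$
For $\lambda\ne0$, choose $i=i(\lambda)$ with $\lambda_i\ne0$. Then $\kappa(u-\lambda)=u_ih_\lambda(u)$, where $h_\lambda$ has spectrum in $[0,\delta]^n$. The functions $h_\lambda$ are uniformly bounded, by Bernstein's inequality. By \eqref{homotopy},
$$\varphi(z)\varphi(u)\kappa(u)^2c=-\partial\Big(\varphi(z)\varphi(u)\sum_{\lambda\ne0}h_\lambda(u)\,e_{i(\lambda)}\wedge c^\lambda\Big).$$
The series converges to a bounded function with compact spectrum. Hence the expression in parentheses lies in $\Kk_{j+1}(s',0)$. Finally, $1-\varphi\kappa^2$ vanishes at the origin, so it equals $\sum_i u_i\tilde h_i(u)$, with bounded $\tilde h_i$ whose spectra lie in $[-3\delta,3\delta]^n$. Another application of \eqref{homotopy} proves \eqref{period}.

{\bf Step 2.} Let $r>2^n\delta^{-n}|S(s')|$ and $c_1,\dots,c_r\in\Zz(s,0)$. Attach independent random signs $\theta_{\nu,\gamma}$, $1\le\nu\le r$, to the points $\gamma$ of $\Gamma_\omega(B_\delta)$, and form the stationary random cycles
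$$\tilde c_\nu(w,z)=\sum_{\gamma\in\Gamma_\omega(B_\delta)}\theta_{\nu,\gamma}\,c_\nu(w-\gamma,z-\gamma).$$
They are $O((1+|u|)^{-M})$ for every $M$. For $g=(g_\nu)\in(PW_{[-A,A]^n})^r$ and $k\in\delta\Z^n$, put
$$(I_kg)(w)=\int_{\R^n}\sum_\nu g_\nu(z)\,(\kappa\mathsf A\tilde c_\nu)(w,z)\,e^{2\pi ik\cdot(w-z)}\,dz.$$
The operators $I_k$ are covariant, and bounded by Schur's test. Each of the at most $2^n$ coordinates of $I_kg$ belongs to $PW_{k+S(s')}$. Moreover, $I_k=0$ unless $k\in[-A-A_0,A+A_0]^n$, where $A_0$ does not depend on $A$.

So the operator $(I_k)_k$ maps a space of dimension $r(2A)^n$ into a non-random space of dimension at most
$$2^n|S(s')|\big(2(A+A_0)/\delta+1\big)^n.$$
For large $A$ the latter number is smaller. By Lemma \ref{dim}, there is almost surely a non-zero $g$ with $I_kg=0$ for all $k$. Up to non-zero factors, $I_kg$ are the Fourier coefficients in $z$ of the periodic function in \eqref{period}, for $c=\sum g_\nu(z)\tilde c_\nu$. So this periodic function vanishes.

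{\bf Step 3.} By covariance and Fubini's theorem, we can fix $\omega=(0,y)+L$ with $|y|<\delta$ so that the conclusion of Step 2 holds for almost all signs. Then $0\in\Gamma_\omega(B_\delta)\subset\Gamma(B_{2\delta})$, and \eqref{period} applies. It shows that the classes of $\varphi(z)\tilde c_1,\dots,\varphi(z)\tilde c_r$ in $H_j(s',0)$ are linearly dependent over $\Rr$. Hence their exterior product over the field of fractions is zero.

Choose the signs so that this remains true for all $2^r$ values of $(\theta_{1,0},\dots,\theta_{r,0})$. Multiply these $2^r$ identities by $\theta_{1,0}\cdots\theta_{r,0}$ and add them. By multilinearity, the exterior product of the classes of $\varphi(z)c_1,\dots,\varphi(z)c_r$ vanishes. So the rank is less than $r$.
\end{proof}

\subsection{Rigid systems}
A {\it system} $X$ is a family of vector spaces $X(a)$, $a\in\Pp$, with linear structure maps $X(a)\to X(b)$, $a\le b$, which respect composition. A morphism of systems is a family of linear maps commuting with the structure maps. The next definition says that $y$ can be changed arbitrarily at the cost of an arbitrarily small increase of the level.

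\begin{definition}\label{rigid}
A system $X$ is rigid if for all $0<s_-<s_+<s_0$ there are a vector space $G$ and linear maps
$$\alpha_a:X(a)\to G\quad(a\text{ of level}\le s_-),\qquad\beta_b:G\to X(b)\quad(b\text{ of level}\ge s_+),$$
which commute with the structure maps, and such that $\beta_b\alpha_a$ is the structure map whenever $a$ and $b$ have the same $y$-coordinate.
\end{definition}

\begin{lemma}\label{formal}
{\rm(a)} The kernel and the cokernel of a morphism of rigid systems are rigid. Hence the homology of a complex of rigid systems is rigid.

{\rm(b)} Let $X$ be rigid, and let linear maps $\pi_a$ from $X(a)$ to a fixed vector space commute with the structure maps. If the level of $a$ is less than that of $b$, then $\pi_a(X(a))\subset\pi_b(X(b))$.
\end{lemma}

\begin{proof}
Any two points of a strip $\{t\le s\le t'\}\subset\Pp$, $t<t'$, can be joined within the strip by a finite chain in which neighbors are comparable.

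(a) Let $\phi:X\to X'$ be a morphism, and let $s_-<t<t'<s_+$. Take $G,\alpha,\beta$ for $X$ and the levels $s_-,t$. Take $G',\alpha',\beta'$ for $X'$ and the levels $t',s_+$. For $d$ in the strip $t\le s\le t'$, consider $\rho=\alpha'_d\phi_d\beta_d:G\to G'$. This map is the same for comparable points $d$, so it does not depend on $d$. Choosing $d$ with the same $y$-coordinate as $a$, respectively $b$, we get
$$\rho\alpha_a=\alpha'_a\phi_a,\qquad\beta'_b\rho=\phi_b\beta_b$$
for $a$ of level at most $s_-$ and $b$ of level at least $s_+$. So $\ker\rho$ with the maps $\alpha,\beta$ serves for $\ker\phi$, and $\operatorname{coker}\rho$ with the maps $\alpha',\beta'$ serves for $\operatorname{coker}\phi$.

(b) Take $G,\alpha,\beta$ for the levels of $a$ and $b$. In the same way, $\pi_b\beta_b$ does not depend on the $y$-coordinate of $b$. Hence $\pi_a=\pi_b\beta_b\alpha_a$.
\end{proof}

For an $\Rr$-module $M$ and $I\subset\{1,\dots,n\}$, let $M_I$ be the localization of $M$ in which we invert all $g\in\Rr$ with $g(0)\ne0$, together with the coordinates $z_i$, $i\in I$. The \v Cech complex of $M$ is
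$$C^p(M)=\bigoplus_{|I|=p+1}M_I,\qquad0\le p\le n-1,$$
with the usual alternating differential. Denote its cohomology by $\check H^p(M)$. It plays the role of the cohomology of a punctured neighborhood of the origin in $\Cc^n$. Each $C^p$ is an exact functor.

Call $M$ {\it negligible} if the annihilator of each of its elements has a discrete zero set in $\Cc^n$.

\begin{lemma}\label{neg}
A map of $\Rr$-modules whose kernel and cokernel are negligible induces isomorphisms on all $\check H^p$.
\end{lemma}

\begin{proof}
It suffices to show that $M_I=0$ when $M$ is negligible and $I\ne\emptyset$. Let $\mathfrak m=(z_1,\dots,z_n)\subset\Rr$. Dividing by one variable at a time, we see that $\mathfrak m^k$ consists of all elements of $\Rr$ which vanish at $0$ to order at least $k$.

Let an ideal $\mathfrak a\subset\Rr$ have a discrete zero set. By the Nullstellensatz for convergent power series, for some $k$ every monomial of degree $k$ is, near $0$, a combination of elements of $\mathfrak a$ with holomorphic coefficients. Replacing the coefficients by Taylor polynomials gives $\mathfrak m^k\subset\mathfrak a+\mathfrak m^{k+1}$. The ideal $\mathfrak m^k$ is finitely generated. So by Nakayama's lemma, $\mathfrak m^k\subset\mathfrak a$ after localization at $\mathfrak m$. Now take for $\mathfrak a$ the annihilator of an element of $M$.
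\end{proof}

\begin{proposition}\label{e2}
For all $p$ and $j$, the system $X(a)=\check H^p(H_j(a))$ is rigid.
\end{proposition}

\begin{proof}
Fix $s_-<s_+$.

{\bf Step 1.} By Lemma \ref{rank}, the rank of $J((s_-+v,0),(s_+-v,0))$ is finite for $0<v<(s_+-s_-)/2$. It is non-decreasing in $v$, so it has a constant value $r$ on some subinterval $|v-v_0|\le4\eta$. Put $t=s_-+v_0$ and $t'=s_+-v_0$. We claim that
\begin{equation}\label{const}
\operatorname{rank}J((s,y),(s',y'))=r\quad\text{if }|s-t|\le2\eta,\ |s'-t'|\le2\eta,\ |y-y'|\le\eta.
\end{equation}
Since $p_2L$ is dense, after applying some $T_l$ we may assume that $|y|,|y'|\le2\eta$. Then $(s,y)$ lies between the points $(t\pm4\eta,0)$, and $(s',y')$ lies between the points $(t'\pm4\eta,0)$. The rank of $J(a,b)$ is non-decreasing in $a$ and non-increasing in $b$, and \eqref{const} follows.

{\bf Step 2.} Let $L_\eta=\{l\in L:|p_2l|\le\eta\}$, and let $\Theta$ be the Fr\'echet space of rapidly decreasing sequences on $L_\eta$. For $c\in\Kk_j(a)$ and $\theta\in\Theta$, put
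$$c_\theta=\sum_{l\in L_\eta}\theta_lT_lc\in\Kk_j(a+\eta).$$

\begin{claim}\label{baire}
Let $M$ be a module of the form $\Bb(d)$ or $\Zz(d')+\Bb(d)$, where $d,d'\in\Pp$. Let $M'$ be a module containing $T_l^{-1}M$ for all $l\in L_\eta$. Suppose that for every $\theta\in\Theta$ there is a non-zero $g\in\Rr$ with $gc_\theta\in M$. Then the ideal $\{g\in\Rr:gc\in M'\}$ has a discrete zero set.
\end{claim}

To see this, let $\Sigma$ be that zero set, and let $\{\zeta_k\}$ be a countable dense subset of $\Sigma$. For $l\in L_\eta$, the set
$$\Theta_{k,l}=\{\theta:\ gc_\theta\in M\text{ for some }g\in\Rr\text{ with }g(\zeta_k+p_1l)\ne0\}$$
is a linear subspace of $\Theta$. It does not contain the $l$-th unit vector, because $gT_lc\in M$ implies $g(\cdot+p_1l)c\in M'$.

Each $\Theta_{k,l}$ is a Souslin set. Indeed, $\Rr$ is a countable union of compact families of entire functions, and $M$ is a countable union of continuous images of separable Fr\'echet spaces, obtained by bounding the spectrum. A Souslin set has the Baire property, and a proper linear subspace with the Baire property is meager \cite[Theorems 21.6 and 9.9]{kechris}. So some $\theta$ lies outside all $\Theta_{k,l}$. The corresponding non-zero $g$ vanishes on $\Sigma+\Gamma(B_\eta)$. By Lemma \ref{zero}, $\Sigma$ is discrete, which proves the claim.

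{\bf Step 3.} Let $0\le v\le v'\le\eta$ and $|y-y'|\le v'-v$. Put
$$a=(t+v,y),\quad b=(t'+v,y),\quad a'=(t+v',y'),\quad b'=(t'+v',y').$$
We show that the map $J(a,b)\to J(a',b')$ has negligible kernel and cokernel.

An element of the kernel is represented by some $c\in\Zz(a)\cap\Bb(b')$. Then $c_\theta\in\Zz(a+\eta)\cap\Bb(b'+\eta)$. By \eqref{const}, the kernel of the surjection
$$J(a+\eta,b-\eta)\to J(a+\eta,b'+\eta)$$
has rank zero. So $gc_\theta\in\Bb(b-\eta)$ for some $g\ne0$. Apply Claim \ref{baire} with $M=\Bb(b-\eta)$ and $M'=\Bb(b)$.

An element of the cokernel is represented by some $c\in\Zz(a')$. Then $c_\theta\in\Zz(a'+\eta)$. By \eqref{const}, the cokernel of the inclusion
$$J(a-\eta,b'-\eta)\subset J(a'+\eta,b'-\eta)$$
has rank zero. Apply Claim \ref{baire} with $M=\Zz(a-\eta)+\Bb(b'-\eta)$ and $M'=\Zz(a)+\Bb(b')$.

{\bf Step 4.} Put $G(v,y)=\check H^p\big(J((t+v,y),(t'+v,y))\big)$ for $0\le v\le\eta$. By Step 3 and Lemma \ref{neg}, all the maps $G(v,y)\to G(v',y')$, $|y-y'|\le v'-v$, are isomorphisms.

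For $y$ in the ball of radius $\eta/3$ about a point $y_0$, identify the spaces $G(0,y)$ with each other through $G(\eta/3,y_0)$. If the balls about $y_0$ and $y_0'$ intersect, the two identifications agree on the intersection, since both are induced by the maps to $G(\eta,y_0)$. So the spaces $G(0,y)$ form a local system on $\R^m$. As $\R^m$ is simply connected, they are all identified with a single space $G$. Define $\alpha_{(s,y)}$ and $\beta_{(s',y)}$ as the compositions
$$X(s,y)\to X(t,y)\to G(0,y)=G,\qquad G=G(0,y)\to X(t',y)\to X(s',y).$$
Clearly $\beta_{(s',y)}\alpha_{(s,y)}$ is the structure map.

It remains to see that $\alpha$ and $\beta$ commute with the structure maps. By subdividing a segment, it suffices to consider comparable points whose $y$-coordinates satisfy $|y-y'|<\eta/3$. The two maps to be compared for $\alpha$ become equal after composition with the isomorphism $G\to G(\eta/3,y)$. The two maps to be compared for $\beta$ both equal this isomorphism followed by the natural map out of $G(\eta/3,y)$.
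\end{proof}

\subsection{Proof of Theorem \ref{key}}
Let $a_1=(s_1,y_1)$ and $f_*$ be as in Lemma \ref{start}. Fix $s_2\in(s_1,s_0)$, and put $a_2=(s_2,0)$.

{\bf Step 1.} Consider the double complex $C^p(\Kk_j(a))$, with total degree $p-j$ and total differential $D$. Since the functors $C^p$ are exact, its spectral sequence has second page
$$E_2^{p,j}(a)=\check H^p(H_j(a)).$$
All the differentials are morphisms of systems, and only finitely many are non-zero. By Proposition \ref{e2} and Lemma \ref{formal}(a), every page consists of rigid systems. In particular, $E_\infty^{0,0}(a)\subset\check H^0(H_0(a))$ is rigid. This space consists of the classes of the first components of the $D$-cocycles
$$x=(x_0,\dots,x_{n-1}),\qquad x_p\in C^p(\Kk_p(a)).$$

{\bf Step 2.} Split $c\in\Kk_0(a)$ as $c_1+\dots+c_N$, according to the cubes containing its spectrum in $w$. Set
$$\pi(c)=(c_1(z,z),\dots,c_N(z,z))\in\Rr^N.$$
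The map $\pi$ is $\Rr$-linear and vanishes on boundaries. So it induces maps $E^{0,0}_\infty(a)\to\check H^0(\Rr^N)$, which commute with the structure maps.

Let $c_*(w,z)=f_*(w)\varphi(z)$, where $\varphi$ is a Schwartz function with compact spectrum and $\varphi(0)=1$. Regarded as a constant \v Cech cochain, $c_*\in\Kk_0(a_1)$ is a $D$-cocycle. By Lemma \ref{formal}(b), there is a $D$-cocycle $x$ for the parameter $a_2$ such that
$$\pi(x_0)=\pi(c_*).$$

{\bf Step 3.} Define $\Kk'_j$ in the same way as $\Kk_j(a)$, with $E(s_2)$ in place of $V(a)$. It contains both $\Kk_j(a_1)$ and $\Kk_j(a_2)$. The sequence
\begin{equation}\label{exact}
0\to\Kk_n'\xrightarrow{\partial}\dots\xrightarrow{\partial}\Kk'_0\xrightarrow{\pi}\Rr^N
\end{equation}
is exact. Indeed, write
$$c(w,z)=\iint h(\xi,\tau)e^{2\pi i(\xi\cdot(w-z)+\tau\cdot z)}\,d\xi\,d\tau.$$
Here $h$ runs over the smooth compactly supported functions vanishing for $\xi\notin S(s_2)$. Multiplication by $w_i-z_i$ becomes a multiple of $\partial/\partial\xi_i$, and $\pi$ becomes integration in $\xi$ over each cube. So \eqref{exact} is the Poincar\'e lemma for forms supported in a cube, with the parameter $\tau$.

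Applying the exact functors $C^p$ to \eqref{exact}, we can solve successively for $q_j\in C^{j-1}(\Kk'_j)$, $j=1,\dots,n$, so that
\begin{equation}\label{cob}
D(q_1,\dots,q_n)=c_*-x.
\end{equation}
The last component has the form
$$q_n=\frac{b(w,z)}{g(z)(z_1\cdots z_n)^k}\,e_1\wedge\dots\wedge e_n,\qquad b\in\Kk_0',\quad g\in\Rr,\quad g(0)\ne0.$$
Let $F(w)$ be the coefficient of $(z_1\cdots z_n)^{-1}$ in its Laurent expansion at $z=0$. This is a finite linear combination of $z$-derivatives of $b$ at $z=0$. Hence $F\in E(s_2)$.

{\bf Step 4.} Let $\gamma\in\Gamma(\Omega)$; recall that $\gamma=0$ is included. The cocycle $x$ vanishes at $w=\gamma$, by the definition of $V(a_2)$. Substitute $w=\gamma$ in \eqref{cob}, and pass to germs at $z=0$. Up to signs, we find that
$$\big(c_*(\gamma,\cdot),q_1(\gamma,\cdot),\dots,q_n(\gamma,\cdot)\big)$$
is a cocycle in the tensor product of two complexes over the ring $\mathcal O=\Cc\{z\}$. One is the Koszul complex of $\gamma-z$. The other is the augmented \v Cech complex
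$$\mathcal O\to\bigoplus_i\mathcal O[z_i^{-1}]\to\dots\to\mathcal O[(z_1\cdots z_n)^{-1}].$$

The augmented \v Cech complex has cohomology only at the last place. That cohomology is the span $\mathcal H$ of the monomials all of whose exponents are negative. So the cohomology of the tensor product, in the degree of our cocycle, is
\begin{equation}\label{socle}
\{h\in\mathcal H:\ (\gamma_i-z_i)h=0\text{ in }\mathcal H,\ i=1,\dots,n\}.
\end{equation}
The class of the cocycle is the image of $q_n(\gamma,\cdot)$ in $\mathcal H$.

If $\gamma\ne0$, then some $\gamma_i-z_i$ is a unit of $\mathcal O$, and the space \eqref{socle} is zero. Hence $F(\gamma)=0$.

If $\gamma=0$, the space \eqref{socle} is spanned by $(z_1\cdots z_n)^{-1}$. So the class is non-zero exactly when $F(0)\ne0$. On the other hand, the Koszul complex of $-z$ is a resolution of $\mathcal O/(z)=\Cc$. Computing the same cohomology in the other order, we identify the class with $\pm c_*(0,0)=\pm1$. Therefore $F(0)\ne0$, and $F/F(0)$ has all the required properties. \qed

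\end{document}
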